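\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\dx}{\partial_x}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DR}{\mathrm{DR}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{ex}[defn]{Example}
\newtheorem{notation}[defn]{Notation}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
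\newtheorem{conj}{Conjecture}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{W-algebras of isolated singularities and the quantum double ramification hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum double ramification (DR) hierarchy of Buryak and Rossi quantizes the first Poisson bracket of a cohomological field theory. A homogeneous theory has a second bracket, which for a simple singularity is the classical limit of a W-algebra. We construct such a W-algebra, at an arbitrary level, for every isolated hypersurface singularity, and more generally for every Frobenius manifold with smooth spectral cover. It is a freely generated vertex algebra over the power series in the dispersion parameter and two Planck constants, and it is holomorphic at the non-semisimple points. It degenerates to the algebra of Buryak and Rossi, and its classical limit is the bihamiltonian structure of the DR hierarchy. The quantum DR flows extend to it and commute at one loop.
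\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Witten--Kontsevich theorem was the first of many results relating the moduli spaces of curves to integrable systems. Today one attaches to a semisimple cohomological field theory (CohFT) two Hamiltonian hierarchies: the one of Dubrovin and Zhang \cite{DZ01} and the double ramification (DR) hierarchy of Buryak \cite{Bur}. They are Miura equivalent \cite{DRDZ}.

\medskip

The DR hierarchy is defined for every CohFT, and Buryak and Rossi quantized it \cite{BR16}. Its quantum tau functions were defined in \cite{BDGR}, and Blot, Lewa\'nski and Shadrin expressed their coefficients as intersection numbers \cite{BLS}. This quantum theory is built on the first Poisson bracket. That bracket is constant, so the underlying algebra is a Heisenberg algebra and depends only on the rank of the CohFT.

\medskip

A homogeneous CohFT has a second Poisson bracket, which is nonlinear and does depend on the theory. In 1998 Dubrovin and Zhang computed it up to genus one and recognized in it a classical W-algebra \cite{DZ98}. A formula in all genera in terms of DR cycles was proposed in \cite{BRS} and proved in the semisimple case in \cite{BR24}.

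\medskip

For a simple singularity the second bracket has a well-known quantization, the principal W-algebra of the corresponding ADE Lie algebra \cite{FL,FF}. Bakalov and Milanov related it, at the self-dual level, to the vanishing cycles \cite{BM}. These constructions rely on a finite root system, which the other singularities do not have. No general existence theorem can replace it, since the quantization of a Poisson vertex algebra may be obstructed, see \cite{BN,FCF}. The difficulty is concentrated on the discriminant. Away from it the second bracket is constant in suitable coordinates, but the point that represents the singularity itself is the most singular point of the discriminant.

\medskip

The purpose of this paper is to show that the W-algebra exists for every isolated hypersurface singularity.
\begin{enumerate}
\item We quantize both brackets at once. The result is a vertex algebra over $\CC[[\epsilon^2,\hbar_1,\hbar_2]]$, freely generated by as many fields as the Milnor number. It is determined by one local central charge, $1+6\epsilon^2/\hbar_2$.
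\item At $\hbar_2=0$ it is the Heisenberg algebra of the quantum DR hierarchy, and its classical limit is the DR pencil in all genera. The quantum DR flows extend to derivations of it.
\end{enumerate}
We prove that the extended flows commute at one loop, to all orders in $\epsilon$. Their commutativity to all orders in $\hbar_2$ is not proved here and is left as a conjecture.

\medskip

The construction uses no Lie algebra attached to the singularity. Outside a subset of codimension four, the discriminant is locally that of a product of symmetric groups, and the W-algebras of type $A$ provide local quantizations. The obstructions to gluing them lie in a second cohomology group, which the removal of a subset of codimension four does not change. The glued algebra then extends by Hartogs' theorem.

Several ingredients are borrowed. Vertex algebras over power series and their localization go back to \cite{Li,AKM}, and their gluing to \cite{GMS}. Reducing a statement on an arbitrary singularity to type $A$ by Hartogs' theorem is the strategy that Milanov used for the ancestor potential \cite{Mil}.

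\subsection{Outline of the paper}
Sections~\ref{sec:background} and~\ref{sec:typeA} recall the DR hierarchy and the W-algebras of type $A$. The results are stated in Section~\ref{sec:main}, and the rest of the paper contains their proofs.

\subsection{The Poisson pencil of the DR hierarchy}\label{sec:background}

\subsubsection{Frobenius manifolds}

\begin{notation}
We fix a Frobenius manifold $M$ which is a ball centred at $0$ in flat coordinates $u^1,\dots,u^N$. We denote by $\eta$ its metric, by $\circ$ its product, by $e=\partial/\partial u^1$ its unit and by $E$ its Euler field. The charges are $q_\alpha$, the conformal dimension is $\delta$, and $\mu=\mathrm{diag}(q_\alpha-\delta/2)$. The intersection form is $\sg^{\alpha\beta}=E^\gamma c_\gamma^{\alpha\beta}$.
\end{notation}

\begin{defn}
We say that $M$ is \emph{of Landau--Ginzburg type} if its spectral cover, that is, the analytic spectrum of the sheaf of algebras $(TM,\circ)$, is smooth.
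\end{defn}

The main example is the base of the miniversal unfolding of an isolated hypersurface singularity, with any of its Saito structures \cite{Her}. Semisimple Frobenius manifolds are also of this type, and non-semisimple examples from quantum cohomology are given in \cite{PS}. Conversely, by \cite[Theorems~2.11 and~5.6]{Her}, each germ of a manifold of Landau--Ginzburg type is, as an F-manifold, a product of bases of miniversal unfoldings. On each factor the eigenvalues of $E\circ$ are the critical values, up to an additive constant. In particular, $M$ is generically semisimple.

\subsubsection{Differential polynomials and the pencil}
Let $\cA_M=\cO(M)[u^\alpha_s:s\ge1]$, with $\deg u^\alpha_s=s$ and $\dx=\sum_{s\geq 0} u^\alpha_{s+1}\partial/\partial u^\alpha_s$. A skew-adjoint matrix differential operator $K$ defines a $\lambda$-bracket by $\{u^\alpha{}_\lambda u^\beta\}_K=K^{\beta\alpha}(\lambda)$. The two dispersionless Poisson operators of $M$ are
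\begin{equation}
P_1^{\alpha\beta}=\eta^{\alpha\beta}\dx,\qquad
P_2^{\alpha\beta}=\sg^{\alpha\beta}\dx+(\tfrac12-\mu_\beta)\,c^{\alpha\beta}_\gamma u^\gamma_1 .
\end{equation}

We regard the pencil $\bP=\hbar_1P_1+\hbar_2P_2$ as a family over the line $\PP^1$ with homogeneous coordinates $[\hbar_1:\hbar_2]$, and we put $X=M\times\PP^1$. Let $\cA=\bigoplus_d\cA_d$ be the sheaf of differential polynomials with coefficients in $\cO_X$. Functions on $\PP^1$ are constants for all the operations below, and \emph{coordinates} always means coordinates along the fibres of $X\to\PP^1$. The twist of a sheaf by $\cO_{\PP^1}(m)$ is denoted by $(m)$. Its sections are homogeneous of degree $m$ in $(\hbar_1,\hbar_2)$.

The \emph{discriminant} $\Delta\subset X$ is given by $\det(\hbar_1+\hbar_2E\circ)=0$. It does not meet the fibre $\hbar_2=0$. Locally we write $\bP=\hbar P$, where $\hbar$ is a non-vanishing one among $\hbar_1,\hbar_2$. Near $\Delta$ we always take $\hbar=\hbar_2$.

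\subsubsection{The DR pencil}
Let $(c_{g,n})$ be a homogeneous CohFT with unit whose Frobenius manifold is $M$. We call it \emph{convergent} if its shifts are holomorphic on $M$. In the Fourier variables $u^\alpha=\sum_a p^\alpha_ae^{\ii ax}$, put
\begin{align}\label{eq:gbar}
\overline g_{+}&=\sum_{g\ge1,\ n\ge2}\frac{(-\epsilon^2)^g}{n!}\sum_{\sum a_i=0}\left(\int_{\DR_g(a_1,\dots,a_n)}\lambda_g\,c_{g,n}(e_{\alpha_1},\dots,e_{\alpha_n})\right)\prod_i p^{\alpha_i}_{a_i}\\
&=-\frac{\epsilon^2}{48}\int \mathrm{tr}(u_x\circ u_x\circ)\,dx+O(\epsilon^4).\notag
\end{align}
The operator of \cite{BRS} is
\begin{gather}\label{eq:K2}
K_2=P_2+\dx\,\Omega^0\,(\tfrac12-\mu)+(\tfrac12-\mu)\,\Omega^0\,\dx+\dx\,\Omega^1\,\dx,\\
(\Omega^k)^{\alpha\beta}=\eta^{\alpha\gamma}\eta^{\beta\rho}\sum_{s\ge k}\binom sk\Big(\frac{\partial}{\partial u^\rho_s}\frac{\delta\overline g_+}{\delta u^\gamma}\Big)\dx^{s-k},\notag
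\end{gather}
where products are compositions of operators.

\begin{prop}[\cite{BR24}]\label{prop:BR}
The operators $P_1$ and $K_2$ form a Poisson pencil. The $K_2$-flow of each DR Hamiltonian is a linear combination of $P_1$-flows of DR Hamiltonians. Consequently, the DR flows preserve both brackets.
\end{prop}

This is proved in \cite{BR24} for semisimple CohFTs. In our setting it holds on $M$ by analytic continuation, since the construction commutes with shifts.

\subsubsection{The quantum DR flows}\label{sec:qDR}
Set $\deg\epsilon^2=\deg\hbar_1=\deg\hbar_2=-2$. We take $\hbar_1$ to be $-\ii$ times the Planck constant of \cite{BR16,BLS}. Then the star product of these papers is the Wick product with propagator
\begin{equation}
-\hbar_1\eta^{\alpha\beta}\sum_{k>0}k\,e^{\ii k(x-x')}=\frac{\hbar_1\eta^{\alpha\beta}}{(x-x')^2}+\text{regular terms}.
\end{equation}
The regular terms contribute to a commutator only in lower degree. The quantum DR Hamiltonians commute and have degree at most $0$. Hence the components $H_{d,\alpha}$ of degree $0$ of their densities define commuting derivations
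\begin{equation}
D^{\DR}_{d,\alpha}=\hbar_1^{-1}(H_{d,\alpha})_{(0)}
\end{equation}
of the Heisenberg vertex algebra $[u^\alpha{}_\lambda u^\beta]=\hbar_1\eta^{\alpha\beta}\lambda$. We call them the \emph{quantum DR flows}. Our conventions on vertex algebras are those of \cite{Kac}.

\subsection{Background on W-algebras of type \texorpdfstring{$A$}{A}}\label{sec:typeA}

Let $\fh_n=\{\sum v^i=0\}\subset\CC^n$, with the standard quadratic form. A \emph{model} is a quotient $V/G$, where
\begin{equation}
V=\fh_{n_1}\oplus\dots\oplus\fh_{n_r}\oplus\CC^{n_0},\qquad G=S_{n_1}\times\dots\times S_{n_r}.
\end{equation}
It is an affine space, and the constant bracket of $V$ descends to it. For $G=S_2$ we use coordinates $y=\frac14(v^1-v^2)^2$ and orthonormal coordinates $v^a$ on $\CC^{n_0}$, in which
\begin{equation}\label{eq:A1}
P^{yy}=2y\dx+y_x,\qquad P^{ab}=\delta^{ab}\dx,\qquad P^{ya}=0 .
\end{equation}
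These equations determine $y$, and they determine the $v^a$ up to an affine orthogonal map.

\begin{lem}\label{lem:normal}
Let $M$ be of Landau--Ginzburg type. There is a closed analytic subset $Z\subset X$ of codimension at least $4$ such that, near each point of $X\setminus Z$, suitable coordinates identify $P$ with the bracket of a model near its origin.
\end{lem}

The proof is given in Section~\ref{sec:normal}. The \emph{type} of a point of $X\setminus Z$ is the Dynkin type of $G$. For $j=2,3$ let $\Delta_j\supset Z$ be the locus where $0$ is an eigenvalue of $\hbar_1+\hbar_2E\circ$ of multiplicity at least $j$. By the lemma it has codimension at least $j$. The points outside $\Delta_2$ have type $\varnothing$ or $A_1$, and those of $\Delta_2\setminus\Delta_3$ have type $2A_1$ or $A_2$.

Let $H(V)$ be the Heisenberg vertex algebra over $\CC[q,\hbar]$ with $[a_\lambda b]=\hbar(a,b)\lambda$ for $a,b\in V^*$, where $\deg q=-1$. Normal ordering identifies it with the differential polynomials on $V$. The quantum Miura transformation defines elements $w_k\in H(\fh_n)$ by
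\begin{equation}\label{eq:Miura}
L=(q\dx+v^1)\cdots(q\dx+v^n)=(q\dx)^n+\sum_{k=2}^nw_k\,(q\dx)^{n-k}.
\end{equation}

\begin{prop}[{\cite{FL}, \cite[Theorem~2.1, Corollary~2.2]{AM}}]\label{prop:FL}
For generic complex values of $(q,\hbar)$, the elements $w_2,\dots,w_n$ freely generate a vertex subalgebra of $H(\fh_n)$.
\end{prop}

In \cite{AM} one has $\hbar=q+1$. The generic case follows by rescaling $v$.

\section{Main statements}\label{sec:main}

From now on $M$ is of Landau--Ginzburg type.

\subsection{The W-algebra of a Frobenius manifold}
Consider the sheaf $\hA=\prod_{l,m\ge0}\epsilon^{2l}\cA(m)$. Locally it is $\cA[[\epsilon^2,\hbar]]$, and
\begin{equation}
\Gamma(X,\hA)=\cA_M[[\epsilon^2,\hbar_1,\hbar_2]].
\end{equation}
We call $l+m$ the \emph{order}, and we write $\fm^k$ for the terms of order at least $k$.

\begin{defn}\label{def:quant}
A \emph{quantization} of the pencil over an open set $U\subset X$ is a family of products $a_{(n)}b$, $n\in\mathbb Z$, on $\hA|_U$ with the following properties.
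\begin{itemize}
\item Modulo each $\fm^k$ they define a sheaf of vertex algebras with vacuum $1$ and translation operator $\dx$. The $n$-th product has degree $-n-1$.
\item They are linear over $\epsilon^2$, $\hbar$ and the functions on $\PP^1$. In each order, and on each $\cA_d\times\cA_{d'}$, they are holomorphic bidifferential operators in $u^1,\dots,u^N$.
\item We have $a_{(-1)}b\equiv ab$ modulo $\fm$, and $[a_\lambda b]\equiv\{a_\lambda b\}_{\bP}$ modulo $\hbar\fm$.
\end{itemize}
An \emph{isomorphism} is a map $\id+O(\fm)$ of degree $0$ which respects the products, has the same linearity, and is a differential operator in each order on each $\cA_d$. \emph{Generators} are $N$ sections of degree $0$ whose reductions modulo $\fm$ are coordinates.
\end{defn}

\begin{defn}
A quantization is \emph{standard} if near each point of type $A_1$ it has generators $\mathsf y,\mathsf v^a$ with
\begin{equation}\label{eq:standard}
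[\mathsf y_\lambda\mathsf y]=\hbar_2\Big((\dx+2\lambda)\mathsf y+\frac{\hbar_2+6\epsilon^2}{12}\lambda^3\Big),\qquad
[\mathsf v^a{}_\lambda\mathsf v^b]=\hbar_2\delta^{ab}\lambda,\qquad[\mathsf y_\lambda\mathsf v^a]=0 .
\end{equation}
In other words, $\mathsf y/\hbar_2$ is a Virasoro field of central charge $1+6\epsilon^2/\hbar_2$.
\end{defn}

\begin{thm}\label{thm:main}
Let $M$ be a Frobenius manifold of Landau--Ginzburg type, for instance that of an arbitrary isolated hypersurface singularity. Then its pencil has a standard quantization $\cW_M$ over the whole of $X$, and $\cW_M$ is unique up to isomorphism.
\end{thm}

The proof is given in Section~\ref{sec:proof}. Thus $\cA_M[[\epsilon^2,\hbar_1,\hbar_2]]$ is an $\fm$-adic vertex algebra. It is freely generated by $N$ fields, in the sense that each element is a symmetrically ordered differential polynomial in them in exactly one way (Lemma~\ref{lem:order}). Its specialization at $\hbar_1=0$ quantizes the second bracket, and we call it the \emph{W-algebra of $M$}.

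\begin{ex}
For the trivial CohFT we have
\begin{equation}
[u_\lambda u]=\hbar_1\lambda+\hbar_2\Big(u\lambda+\tfrac12u_x+\frac{\hbar_2+6\epsilon^2}{48}\lambda^3\Big).
\end{equation}
For the singularity $A_{n-1}$, Propositions~\ref{prop:unique} and~\ref{prop:model} show that the W-algebra is the one defined by \eqref{eq:Miura} with $q^2=-\epsilon^2$.
\end{ex}

\subsection{The W-algebra and the DR hierarchy}

\begin{thm}\label{thm:DR}
Suppose that $M$ is the Frobenius manifold of a convergent homogeneous CohFT with unit. Then $\cW_M$ has generators $w^\alpha\equiv u^\alpha$ such that
\begin{equation}\label{eq:OPE}
[w^\alpha{}_\lambda w^\beta]=\hbar_1\eta^{\alpha\beta}\lambda+\hbar_2\{w^\alpha{}_\lambda w^\beta\}_{K_2}+O(\hbar_1\hbar_2,\hbar_2^2).
\end{equation}
\end{thm}

So the one-contraction terms of the operator product expansion are the Hodge integrals over DR cycles that enter \eqref{eq:K2}. At $\hbar_2=0$ we recover the Heisenberg algebra of Section~\ref{sec:qDR}.

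\begin{thm}\label{thm:flows}
Under the same assumption there are derivations $D_{d,\alpha}$ of $\cW_M$ such that
\begin{equation}
D_{d,\alpha}\big|_{\hbar_2=0}=D^{\DR}_{d,\alpha},\qquad [D_{d,\alpha},D_{d',\beta}]=O(\hbar_1\hbar_2,\hbar_2^2).
\end{equation}
\end{thm}

Both theorems are proved in Section~\ref{sec:DR}. At $\hbar_1=0$, Theorem~\ref{thm:flows} gives the first quantum correction to the DR hierarchy with respect to its second bracket. We expect that the integrals of motion of \cite{FF} have an analogue for every singularity.

\begin{conj}
The derivations $D_{d,\alpha}$ can be chosen to commute.
\end{conj}

\subsection{Weighted homogeneous singularities}

\begin{prop}\label{prop:graded}
Suppose that $E=\sum(1-q_\alpha)u^\alpha\partial/\partial u^\alpha$ with rational $q_\alpha$. Then $\cW_M$ has generators $w^\alpha\equiv u^\alpha$ whose $\lambda$-brackets are homogeneous for the weights
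\begin{equation}
\mathrm{wt}\,\dx^sw^\alpha=1-q_\alpha,\qquad \mathrm{wt}\,\epsilon^2=\mathrm{wt}\,\hbar_2=1-\delta,\qquad\mathrm{wt}\,\hbar_1=2-\delta .
\end{equation}
\end{prop}

The proof is given in Section~\ref{sec:graded}. For a simple singularity all the weights are positive, so the $\lambda$-brackets are polynomial in all the variables. For a simple elliptic singularity they are, in each order, polynomial in all the generators except the marginal one.

\begin{ex}
If $\delta\ne1$, the grading $\frac2{1-\delta}\mathrm{wt}+\deg$ gives the generators the conformal weights found in \cite{DZ98}. For the exceptional singularity $x^3+y^7$ we obtain a W-algebra with twelve generators of weights
\[
2,\ -4,\ -10,\ -12,\ -16,\ -18,\ -22,\ -24,\ -28,\ -30,\ -36,\ -42 .
\]
\end{ex}

\subsection{Poisson cohomology of the pencil}
All the statements above rest on the following one. Let $\cF_d=\cA_d/\dx\cA_{d-1}$, $\cV_d\cong\cA_d^N$ and $\cB_d$ be the sheaves of local functionals, evolutionary vector fields and skew-adjoint operators of degree $d$. The Schouten bracket with $\bP$ gives a complex
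\begin{equation}
\cF_{d-1}(m-1)\xrightarrow{\ d_\bP\ }\cV_d(m)\xrightarrow{\ d_\bP\ }\cB_{d+1}(m+1)\xrightarrow{\ d_\bP\ }\cdots .
\end{equation}
For $B\in\cB_3$ and a point of type $A_1$, let $\kappa(B)$ be the restriction to $y=0$ of the coefficient of $\dx^3$ in $B^{yy}$. A \emph{box} is the product of a convex open subset of $M$ and an open subset of $\PP^1$. In particular $X$ is a box, and so is a finite intersection of boxes.

\begin{prop}\label{prop:Poisson}
Let $U$ be a box, $d\ge2$ and $m\ge0$.
\begin{enumerate}
\item Every cocycle in $\Gamma(U,\cV_d(m))$ is $d_\bP\overline f$ for a unique $\overline f\in\Gamma(U,\cF_{d-1}(m-1))$.
\item A cocycle $B\in\Gamma(U,\cB_{d+1}(m+1))$ is exact if $d\ge3$, or if $d=2$ and $\kappa(B)=0$ at all points of type $A_1$.
\end{enumerate}
\end{prop}

\section{Proof of the vanishing of Poisson cohomology}

This section is devoted to Proposition~\ref{prop:Poisson}. We use the following lemma, which is proved in Section~\ref{sec:sheaf}.

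\begin{lem}\label{lem:sheaf}
Let $U$ be a box in some system of coordinates, let $S\subset U$ be a closed analytic subset of codimension at least $c\ge2$, possibly empty, and let $d\ge1$, $m\ge-1$.
\begin{enumerate}
\item We have $H^i(U\setminus S,\cA_d(m))=H^i(U\setminus S,\cF_d(m))=0$ for $1\le i\le c-2$.
\item The variational derivative is injective on $H^0(U\setminus S,\cF_d(m))$ and on $H^1(U\setminus S,\cF_d(m))$.
\item Every section of $\cF_d(m)$ over $U\setminus S$ has a density in $\Gamma(U,\cA_d(m))$.
\end{enumerate}
\end{lem}

\subsection{Points of type \texorpdfstring{$\varnothing$ and $A_1$}{0 and A1}}\label{sec:A1}
We first prove both statements for germs at these points. For type $\varnothing$ this is Getzler's theorem \cite{Get}. For type $A_1$ it is a variant of the computation for the Virasoro algebra in \cite{BDK}.

We use the formalism of \cite{LZ}. Adjoin odd variables $\vartheta_s,\theta_{a,s}$ of degree $s$, dual to the coordinates $y,v^a$ of \eqref{eq:A1}. The $p$-vectors are the densities of degree $p$ in the odd variables, modulo the image of $\dx$. The differential is induced by the odd derivation $Q$ that commutes with $\dx$ and is given by
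\begin{equation}
Qy=2y\vartheta_1+y_1\vartheta_0,\qquad Q\vartheta_0=\vartheta_0\vartheta_1,\qquad Qv^a=\theta_{a,1},\qquad Q\theta_{a,0}=0 .
\end{equation}
Let $h=\partial/\partial\vartheta_1+2\sum_{a,s}v^a_s\,\partial/\partial\theta_{a,s+1}$. The derivation $Qh+hQ$ is diagonal. Its eigenvalue is $s+2$ on $y_s$, it is $s-1$ on $\vartheta_s$, it is $2$ on $v^a_s$ and $\theta_{a,s+1}$, and it is $0$ on $\theta_{a,0}$. Division by the nonzero eigenvalues preserves convergence, so the cohomology of $Q$ is that of the kernel.

The kernel is the free module with basis $1,\vartheta_1,\vartheta_0\vartheta_2,\vartheta_0\vartheta_1\vartheta_2$ over the algebra generated by the $\theta_{a,0}$ and the functions on $\PP^1$. Since $Q\vartheta_1=\vartheta_0\vartheta_2$, the cohomology has basis $1$ and $\vartheta_0\vartheta_1\vartheta_2$. For type $\varnothing$ we omit $y$ and $\vartheta$, and only $1$ remains.

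Let $\int a\,dx$ be a closed $p$-vector of positive degree, $p=1,2$. Then $Qa=\dx b$, where $b$ is $Q$-closed, has the same degree as $a$, and contains $p+1$ odd variables. If $b=Qb'$, then $a-\dx b'$ is $Q$-closed, hence exact. Therefore all classes vanish, except possibly for bivectors of degree $3$ in type $A_1$. There the cohomology embeds in a free module of rank one over the functions on $\PP^1$.

The cocycle $B^{yy}=\dx^3$ has $\kappa=1$. On the other hand $\kappa$ vanishes on coboundaries, since the coefficient of $\dx^3$ in $(d_PY)^{yy}$ is $\pm4y\,\partial Y^y/\partial y_2$. So this cocycle, which is constant along $\PP^1$, generates the cohomology, and a class is zero if and only if its $\kappa$ is zero.

\medskip

Part (1) of the proposition follows. Indeed, local Hamiltonians exist on $U\setminus\Delta_2$. They are unique, because off $\Delta$ the operator $P$ is $\dx$ in flat coordinates, and $\dx$ is injective in positive degree. So they glue, and they extend to $U$ by Lemma~\ref{lem:sheaf}.

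\subsection{Points of type \texorpdfstring{$2A_1$ and $A_2$}{2A1 and A2}}
Let $B$ be as in part (2). We show that it is exact near such a point. Take a polydisc $U'$ in the coordinates $y,t,v^a$ of the model, and let $U^*=U'\setminus\{y=t=0\}$. By Section~\ref{sec:A1}, the local primitives of $B$ on $U^*$ form a torsor under $\cF_{d-1}$. Its class in $H^1(U^*,\cF_{d-1})$ maps to zero in $H^1(U^*,\cV_d)$. This map is the variational derivative followed by $P$. By Lemma~\ref{lem:sheaf} and Hartogs' theorem, it suffices to show that $P$ is injective on $H^1(U^*,\cA_{d-1}^N)$.

The space $H^1(U^*,\cO)$ consists of Laurent series in which only negative powers of $y$ and of $t$ occur. So an element $\xi\in H^1(U^*,\cA_{d-1}^N)$ is a vector of polynomials in the jet variables with such coefficients. The operator $P$ is block diagonal. Up to exchanging $y$ and $t$, its blocks are
\begin{equation}
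\dx,\qquad 2t\dx+t_x,\qquad
\begin{pmatrix}2y\dx+y_x&3t\dx+2t_x\\ 3t\dx+t_x&\frac23(y^2\dx+yy_x)\end{pmatrix},
\end{equation}
where in the last one $y=\frac12\sum(v^i)^2$ and $t=\frac13\sum(v^i)^3$ on $\fh_3$.

Suppose that a block kills $\xi\ne0$. Then the coefficient of the highest power of $t_x$ in $\xi$ is killed, respectively, by
\begin{equation}
\partial_t,\qquad 2t\partial_t+1,\qquad
\begin{pmatrix}2y\partial_t&3t\partial_t+2\\ 3t\partial_t+1&\frac23y^2\partial_t\end{pmatrix}.
\end{equation}
The first two operators are injective on series in negative powers of $t$. For the third, let $a\ge1$ be the least integer such that $t^{-a}$ occurs, with coefficient $(\xi',\xi'')$. The coefficient of $t^{-a}$ in the image is $((2-3a)\xi'',(1-3a)\xi')$, which is not zero. This contradiction proves the injectivity.

\subsection{End of the proof}
We now know that $B$ is locally exact on $U\setminus\Delta_3$. Its primitives form a torsor under $\cF_{d-1}(m-1)$, which is trivial by Lemma~\ref{lem:sheaf} with $c=3$. A primitive on $U\setminus\Delta_3$ extends to $U$ by Hartogs' theorem. This proves Proposition~\ref{prop:Poisson}.

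\section{Proof of the existence and uniqueness of the W-algebra}\label{sec:proof}

We prove Theorem~\ref{thm:main} in four steps. We first establish uniqueness over any box. Next we quantize the models. We then glue these quantizations over $X\setminus Z$, and finally we extend the result to $X$.

\subsection{Step 1: uniqueness}
We need two general lemmas, which are proved in Section~\ref{sec:Weyl}. Let $w^1,\dots,w^N$ be sections of degree $0$ of a quantization. Their reductions define a map $\pi$ to an affine space with coordinates $y^\alpha$. For a linear form $\xi=\sum k_{\alpha,s}y^\alpha_s$ put $\xi(w)=\sum k_{\alpha,s}\dx^sw^\alpha$. The \emph{symmetric ordering} is the linear map defined on polynomials by
\begin{equation}
\sigma_w(\xi^n)=\big(\xi(w)_{(-1)}\big)^n\,1 .
\end{equation}

\begin{lem}\label{lem:order}
The map $\sigma_w$ has degree $0$, commutes with $\dx$ and reduces to $\pi^*$. In each order and each degree it is a differential operator along $\pi$.
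\end{lem}

If the $w^\alpha$ are generators, $\sigma_w$ therefore extends to an invertible map of $\hA$. Transporting the products by it gives an isomorphic quantization, which we call the \emph{Weyl form} with respect to $w$. In a Weyl form we have $\xi_{(-1)}\xi^n=\xi^{n+1}$.

\begin{lem}\label{lem:compare}
Consider two Weyl forms in the same coordinates $u^\alpha$, and suppose that their brackets $[u^\alpha{}_\lambda u^\beta]$ agree modulo $\hbar\fm^k$, where $k\ge1$. Then all their products agree modulo $\fm^{k+1}$. The leading term of the difference of the brackets is $\sum_{l+m=k}\epsilon^{2l}B_l$, where the $B_l\in\cB_{2k+1}(m+1)$ are cocycles. Adding a term $Y$ of order $k$ to the generators of one Weyl form changes this leading term by $\pm d_\bP Y$.
\end{lem}

\begin{prop}\label{prop:unique}
Two standard quantizations over a box are isomorphic.
\end{prop}

\begin{proof}
Near a point of type $A_1$ we may assume that the generators in \eqref{eq:standard} have the same reductions for both quantizations. By Lemma~\ref{lem:compare} the quantizations are isomorphic there.

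Now put both in Weyl form with respect to the $u^\alpha$, and suppose that their brackets agree modulo $\hbar\fm^k$. This is true for $k=1$. If $k=1$, the cocycles $B_l$ are exact near the points of type $A_1$ by the previous paragraph, so $\kappa(B_l)=0$. Hence for every $k$ they are exact on the box, by Proposition~\ref{prop:Poisson}. A change of generators of order $k$ makes the brackets agree modulo $\hbar\fm^{k+1}$. These changes converge $\fm$-adically.
\end{proof}

\subsection{Step 2: quantization of the models}

\begin{prop}\label{prop:model}
Every model $V/G$ has a standard quantization over $\CC[[\epsilon^2,\hbar]]$.
\end{prop}

\begin{proof}
Let $\tau$ be the automorphism of $H(V)$ which sends $q$ to $-q$ and reverses the order of the $v^i$ in each summand $\fh_n$. It sends the operator $L$ of \eqref{eq:Miura} to its formal adjoint. Hence $\tau(w_k)-w_k$ is a linear combination of the $q^j\dx^jw_{k-j}$ with $j\ge1$. Let $w$ be the collection of the elements $\frac12(w_k+\tau w_k)$ for all summands, together with the coordinates of $\CC^{n_0}$. Its reduction modulo $(q,\hbar)$ is the quotient map $\pi\colon V\to V/G$. Let $W\subset H(V)$ be the image of $\sigma_w$.

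\emph{The submodule $W$ is a subalgebra.} Each conformal weight space of $H(V)$ is a free $\CC[q,\hbar]$-module of finite rank. It is graded if $v^i_s$, $q$ and $\hbar$ are given the weights $1$, $1$ and $2$. The ordered monomials in $w$ are homogeneous, and they are linearly independent modulo $(q,\hbar)$ because $\pi^*$ is injective. By the graded Nakayama lemma they are part of a basis, so $H(V)/W$ is free.

For generic $(q,\hbar)$ these monomials span the subalgebra generated by $w$, by Proposition~\ref{prop:FL} and a count of dimensions. So the image in $H(V)/W$ of a product of two of them vanishes generically, and hence vanishes. Moreover, the $\lambda$-brackets lie in $W\cap\hbar H(V)=\hbar W$.

\emph{It defines a quantization.} Define products on the differential polynomials on $V/G$ by
\begin{equation}
\sigma_w(a_{(n)}b)=\sigma_w(a)_{(n)}\sigma_w(b).
\end{equation}
By the Wick formula and Lemma~\ref{lem:order}, the right hand side is in each order a bidifferential operator along $\pi$. This property is the vanishing of iterated commutators with multiplication operators, and $\pi^*$ is injective. By induction on the order, $a_{(n)}b$ is bidifferential. The products thus extend to holomorphic coefficients. The axioms persist, since in each order they are identities between polydifferential operators which hold on polynomials. As $\tau$ fixes $w$, the products are even in $q$, and we put $q^2=-\epsilon^2$.

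\emph{It is standard.} Put $\alpha=v^1-v^2$ and $\beta=\frac12(v^1+v^2)$. Then
\begin{equation}\label{eq:factor}
(q\dx+v^1)(q\dx+v^2)=(q\dx+\beta)^2-\mathsf y,\qquad \mathsf y=\tfrac14\alpha^2+\tfrac q2\alpha_x ,
\end{equation}
and $\mathsf y/\hbar$ is a Virasoro field of central charge $1-6q^2/\hbar$. This settles the case $G=S_2$.

In general, a point of type $A_1$ has a preimage in $V$ whose stabilizer is the group $S_2$ exchanging $v^1$ and $v^2$ in one summand. By \eqref{eq:factor}, the elements $w$ lie in the subalgebra generated by $\mathsf y$ and $\alpha^\perp$, which is the quantization of $V/S_2$. The map $V/S_2\to V/G$ is a local isomorphism at our point. So $\sigma_w$ gives a local isomorphism $\Phi$ of the two quantizations over $\CC[[q,\hbar]]$.

It remains to make $\Phi$ even in $q$. Denote the substitution $q\mapsto-q$ by a bar. The automorphism $\Psi=\Phi^{-1}\overline\Phi$ is congruent to the identity and satisfies $\overline\Psi=\Psi^{-1}$. Then $\Phi\exp(\frac12\log\Psi)$ is an even isomorphism.
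\end{proof}

\subsection{Step 3: gluing outside codimension four}
By Lemma~\ref{lem:normal} and Proposition~\ref{prop:model}, we can cover $X\setminus Z$ by boxes $U_i$ which carry standard quantizations $\cW_i$. By Proposition~\ref{prop:unique} there are isomorphisms $\Phi_{ij}\colon\cW_j\to\cW_i$ over $U_i\cap U_j$. We choose them so that $\Phi_{ji}=\Phi_{ij}^{-1}$.

Suppose that all the automorphisms $\Phi_{ij}\Phi_{jr}\Phi_{ri}$ are congruent to the identity modulo $\fm^k$. This is true for $k=1$. Their terms of order $k$ are derivations of $\cA$ which commute with $\dx$ and preserve $\bP$. By Proposition~\ref{prop:Poisson}(1) they are given by sections of
\begin{equation}
\mathcal G_k=\bigoplus_{l+m=k}\epsilon^{2l}\,\cF_{2k-1}(m-1).
\end{equation}
These sections form a \v Cech $2$-cocycle, because conjugation by $\Phi_{ij}=\id+O(\fm)$ does not change a leading term.

By Lemma~\ref{lem:sheaf} the cover is acyclic for $\mathcal G_k$. By the same lemma with $c=4$ we have
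\begin{equation}
H^2(X\setminus Z,\mathcal G_k)=0 .
\end{equation}
Hence the cocycle is the coboundary of a cochain $(\overline f_{ij})$, and each $\overline f_{ij}$ has a density $f_{ij}$ on $U_i\cap U_j$. The operator $(f_{ij})_{(0)}$ is a derivation of $\cW_i$ of degree $0$ and order $k$. It is defined also for $m=0$, since $\lambda$-brackets are divisible by $\hbar$.

For $i<j$ we replace $\Phi_{ij}$ by $\exp(-(f_{ij})_{(0)})\,\Phi_{ij}$, and $\Phi_{ji}$ by the inverse. The cocycle condition then holds modulo $\fm^{k+1}$. In the limit it holds exactly, and the $\cW_i$ glue to a sheaf $\cW$ on $X\setminus Z$.

\subsection{Step 4: extension}
The part of degree $0$ of $\fm^k\cW/\fm^{k+1}\cW$ is $\bigoplus_{l+m=k}\epsilon^{2l}\cA_{2k}(m)$. For $k\geq 1$ it has no $H^1$ on $X\setminus Z$, by Lemma~\ref{lem:sheaf}. Therefore the coordinates $u^\alpha$ lift, order by order, to global sections $w^\alpha$ of $\cW$.

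The Weyl forms of the $\cW_i$ with respect to $w$ agree on the overlaps, since the $\Phi_{ij}$ intertwine the maps $\sigma_w$. So they define one quantization over $X\setminus Z$. Each of its bidifferential operators has bounded order, by the identity theorem on the connected manifold $X\setminus Z$. The coefficients of these operators are sections of vector bundles on $X$, so they extend across $Z$ by Hartogs' theorem. The conditions of Definition~\ref{def:quant} hold on $X$ by continuity. This proves Theorem~\ref{thm:main}.

\section{Proof of the comparison with the DR hierarchy}\label{sec:DR}

\subsection{The classical limit}
We prove Theorem~\ref{thm:DR}. Take $\cW_M$ in Weyl form. Modulo $(\hbar_1,\hbar_2)$ its $(-1)$-product is commutative and associative, so it is the usual product. The part of the $\lambda$-bracket that is linear in $(\hbar_1,\hbar_2)$ is thus a Poisson pencil $\mathbf K=\bP+O(\epsilon^2)$. By \eqref{eq:standard}, its coefficient of $\epsilon^2$ has $\kappa=\hbar_2/2$.

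We compute the same invariant for $\hbar_1P_1+\hbar_2K_2$. By \eqref{eq:gbar} and \eqref{eq:K2}, the coefficient of $\epsilon^2\dx^3$ in $K_2^{\alpha\beta}$ is
\begin{equation}
\tfrac1{24}(3-\mu_\alpha-\mu_\beta)\,T^{\alpha\beta},
\end{equation}
where $T(a,b)=\mathrm{tr}(a\circ b\,\circ)$ and indices are raised by $\eta$.

By continuity it suffices to work at a semisimple point, with canonical coordinates $r_i$. Put $f_i=\eta(dr_i,dr_i)$. Then $T=\sum dr_i^2$, and $\mu$ has zero diagonal because it is skew-symmetric. So the $(i,i)$ entry of this coefficient is $f_i^2/8$. Let $z=-\hbar_1/\hbar_2$. The metric of $P$ has $(i,i)$ entry $f_i(r_i-z)$. Comparing with \eqref{eq:A1}, we find $dy=(2/f_i)\,dr_i$ along $r_i=z$. Hence $\kappa=\hbar_2/2$ again.

Suppose that the two pencils agree modulo $\epsilon^{2k}$. Both are Poisson, by Proposition~\ref{prop:BR}. So their coefficients of $\epsilon^{2k}$ differ by a cocycle in $\Gamma(X,\cB_{2k+1}(1))$, which has $\kappa=0$ if $k=1$. By Proposition~\ref{prop:Poisson} it is $d_\bP Y$ with $Y\in\Gamma(X,\cV_{2k})$, and $Y$ is constant along $\PP^1$. The resulting changes of generators give
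\begin{equation}
\mathbf K=\hbar_1P_1+\hbar_2K_2 .
\end{equation}

Finally, set $\hbar_2=0$ and compare with the Heisenberg algebra by Lemma~\ref{lem:compare}. The successive differences of the brackets are divisible by $\hbar_1^2$. They are cocycles for $P_1$, hence exact on $M$ by \cite{Get}. So they are removed by changes of generators that are divisible by $\hbar_1$. We make the same changes in $\cW_M$. They do not affect $\mathbf K$, and we obtain \eqref{eq:OPE}.

\subsection{The flows}
We prove Theorem~\ref{thm:flows}. We have $H^0(X,\cF_{d-1}(-1))=0$, by Lemma~\ref{lem:sheaf}(3). So Proposition~\ref{prop:Poisson}(1), applied to the leading term in $\epsilon$, gives the following fact.
\begin{itemize}
\item[$(*)$] A vector field over $\cA_M[[\epsilon^2]]$ which preserves $\mathbf K$, and whose coefficients have degree at least $2$, is zero.
\end{itemize}

Fix $(d,\alpha)$, and let $Y$ be the corresponding dispersionless flow. Adjoin a parameter $\nu$ with $\nu^2=0$ and $\deg\nu=-1$, and compare the Weyl forms with respect to $w$ and to $w+\nu Y$. Their brackets agree modulo $\hbar\fm$, because $d_\bP Y=0$. If they agree modulo $\hbar\fm^k$, then the leading term of their difference is $\nu$ times a cocycle of degree $2k+2$, as in Lemma~\ref{lem:compare}. By Proposition~\ref{prop:Poisson} it is removed by adding to $Y$ a term of order $k$. In the limit the two Weyl forms coincide. This means that $\sigma_{w+\nu Y}=\id+\nu D$ for a derivation $D$ of $\cW_M$.

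By $(*)$ and Proposition~\ref{prop:BR}, the reduction of $D$ modulo $(\hbar_1,\hbar_2)$ is the classical DR flow. Therefore $D|_{\hbar_2=0}-D^{\DR}_{d,\alpha}$ is a derivation of the Heisenberg algebra that is divisible by $\hbar_1$. Vector fields of positive degree preserving $P_1$ are Hamiltonian. So, order by order, this derivation is $f_{(0)}$ for some $f\in\cA_M[[\epsilon^2,\hbar_1]]$. We put $D_{d,\alpha}=D-f_{(0)}$, where the product is now taken in $\cW_M$.

The quantum DR flows commute. Hence $[D_{d,\alpha},D_{d',\beta}]=\hbar_2C$ for a derivation $C$ of degree $4$. The reduction of $C$ modulo $(\hbar_1,\hbar_2)$ preserves $\mathbf K$, so it vanishes by $(*)$. This proves the theorem.

\section{Proof of technical statements}

\subsection{Local form of the pencil}\label{sec:normal}
We prove Lemma~\ref{lem:normal}. Off $\Delta$ the metric of $P$ is flat and nondegenerate, and its flat coordinates depend holomorphically on the point of $\PP^1$. Near $\Delta$ we have $P=P_2-zP_1$. The Frobenius structure extends along the lines of $e$, and $P$ is the pull-back of $P_2$ under $u\mapsto u-ze$. So it suffices to treat $P_2$.

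Write a germ of $M$ as a product of bases of miniversal unfoldings. We put the point in $Z$ if some factor on which $E\circ$ has eigenvalue $0$ is not of type $A$, that is, if its singularity has corank at least $2$. In the critical space of a versal unfolding, the points of corank at least $2$ form a closed analytic subset of codimension $3$ \cite{AGV}. This subset is invariant under translation by $e$, so the vanishing of the critical value is one more condition. The critical space is finite over the base, and hence $Z$ is analytic of codimension at least $4$.

At a point outside $Z$, the factors with eigenvalue $0$ are spaces $\fh_n/S_n$ with their usual discriminants. We obtain a quotient map $\pi\colon(V,0)\to M$ by a product $G$ of symmetric groups, branched along the discriminant.

A generic point of the discriminant is semisimple, since the non-semisimple locus is invariant under $e$. There $\sg=\sum r_if_i\,(\partial/\partial r_i)^2$, only one $r_i$ vanishes, and $\pi$ extracts its square root. So $\pi^*\sg$ is holomorphic and nondegenerate outside codimension $2$. By Hartogs' theorem it is so everywhere.

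This metric is flat and $G$-invariant, so its exponential map linearizes both the metric and the action. The summands $\fh_{n_j}$ and $\CC^{n_0}$ have no irreducible constituent in common, hence they are orthogonal. On each $\fh_{n_j}$ the metric is a multiple of the standard one, and we rescale it. The bracket is determined by the metric off the discriminant, so it is the bracket of the model.

\subsection{Cohomology of the sheaves of local functionals}\label{sec:sheaf}
We prove Lemma~\ref{lem:sheaf}. Scheja's theorem \cite{Sch} states that, for a vector bundle $\cE$, the restriction $H^i(U,\cE)\to H^i(U\setminus S,\cE)$ is bijective for $i\le c-2$. A box is either Stein or the product of a Stein manifold and $\PP^1$. So $H^i(U,\cO(m))=0$ for $i\ge1$ and $m\ge-1$. This proves the statement on $\cA_d(m)$.

Let $\cE^p_d$ be the sheaf of functional $p$-forms of degree $d$, so that $\cE^1_d=\cA_d^N$. The variational complex
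\begin{equation}
0\to\cF_d\to\cE^1_d\to\cE^2_d\to\cdots
\end{equation}
is exact on stalks and on sections over a box, by the radial homotopy formula \cite[Section~5.4]{Olv}. The same formula produces a density. Integration by parts exhibits $\cE^p_d$, for $p\ge1$, as the image of an idempotent differential operator on the free $\cO$-module of vertical $p$-forms of degree $d$.

Hence $\cE^p_d(m)$ has the same sections on $U\setminus S$ as on $U$, and it has no cohomology in degrees $1,\dots,c-2$. All three statements now follow from the spectral sequence
\begin{equation}
H^i(U\setminus S,\cE^p_d(m))\ \Longrightarrow\ H^{i+p-1}(U\setminus S,\cF_d(m)).
\end{equation}

\subsection{Weyl forms}\label{sec:Weyl}
The two proofs below are unchanged if $q$ or $\nu$ is among the parameters.

\begin{proof}[Proof of Lemma~\ref{lem:order}]
The first assertions hold because $\dx$ is a derivation of the $(-1)$-product, which has degree $0$ and reduces to the usual product.

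Write $\xi(w)_{(-1)}=\xi_0+R$, where $\xi_0$ is the multiplication by $\sum k_{\alpha,0}\,\pi^*y^\alpha$. Each term of $R$ is a differential operator, is linear in the $k_{\alpha,s}$, and contains either a formal parameter or some $k_{\alpha,s}$ with $s>0$. By Duhamel's formula,
\begin{equation}
\sigma_w(e^\xi)=e^{\xi_0}\sum_{n\ge0}\ \int_{1\ge t_1\ge\dots\ge t_n\ge0}R(t_1)\cdots R(t_n)\,1\ dt,\qquad R(t)=e^{-t\xi_0}Re^{t\xi_0}.
\end{equation}
In the sum, the coefficient of a given monomial in the parameters and in the $k_{\alpha,s}$ with $s>0$ is a polynomial in the $k_{\alpha,0}$. These polynomials are the symbols of the required differential operators.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Write $[a_\lambda b]=\hbar\{a_\lambda b\}$. Suppose that the two $(-1)$-products and the two brackets $\{\cdot_\lambda\cdot\}$ agree modulo $\fm^j$ for some $j\le k$. This is true for $j=1$.

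In a vertex algebra, the commutator and the associator of the $(-1)$-product are expressed through the $\lambda$-bracket \cite{Kac}, so here they carry a factor $\hbar$. They therefore agree modulo $\fm^{j+1}$. It follows that the term $b$ of order $j$ in the difference of the two products is a symmetric Hochschild cocycle. On a polynomial ring such a cocycle is the coboundary of a linear map $\gamma$ that vanishes on $1$ and on the variables. Since $b(\xi,\xi^n)=0$, we get $\gamma(\xi^{n+1})=\xi\gamma(\xi^n)$. So $\gamma=0$, and $b=0$. The other negative products are obtained from the $(-1)$-product by $\dx$, so they also agree modulo $\fm^{j+1}$.

The non-commutative Wick formula is the Leibniz rule up to a term with a factor $\hbar$. So the term of order $j$ in the difference of the brackets $\{\cdot_\lambda\cdot\}$ satisfies the Leibniz rule. It is also sesquilinear and skew-symmetric. Hence it is a bivector, determined by its values on the $u^\alpha$, and it has degree $2j+1$. The Jacobi identity says that it is a cocycle. If $j<k$ it vanishes, and the induction continues.

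For the last statement, note that $\sigma_{u+Y}-\id$ is, modulo $\fm^{k+1}$, the evolutionary derivation defined by $Y$.
\end{proof}

\subsection{Homogeneous generators}\label{sec:graded}
We prove Proposition~\ref{prop:graded}. A multiple of the weights defines an action of the circle on $X$ and on $\hA$. It preserves $\bP$ and the ratio $\epsilon^2/\hbar_2$, so it sends a standard Weyl form to a standard Weyl form.

Suppose that the brackets of the generators are invariant modulo $\hbar\fm^k$. As in the proof of Proposition~\ref{prop:unique}, their next term differs from each of its rotations by a cocycle, with $\kappa=0$ if $k=1$. The average of these differences is again such a cocycle, so it is exact. A change of generators of order $k$ thus replaces the next term by its average, which is invariant. The proposition follows by induction.

\begin{thebibliography}{DRDZ}

\bibitem[AKM]{AKM} T.~Arakawa, T.~Kuwabara, F.~Malikov, \emph{Localization of affine W-algebras}, Comm. Math. Phys. 335 (2015).

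\bibitem[AM]{AM} T.~Arakawa, A.~Molev, \emph{Explicit generators in rectangular affine W-algebras of type $A$}, Lett. Math. Phys. 107 (2017), arXiv:1403.1017.

\bibitem[AGV]{AGV} V.~Arnold, S.~Gusein-Zade, A.~Varchenko, \emph{Singularities of differentiable maps}, vol.~I, Birkh\"auser, 1985.

\bibitem[BDK]{BDK} B.~Bakalov, A.~De Sole, V.~Kac, \emph{Computation of cohomology of Lie conformal and Poisson vertex algebras}, Selecta Math. 26 (2020).

\bibitem[BM]{BM} B.~Bakalov, T.~Milanov, \emph{W-constraints for the total descendant potential of a simple singularity}, Compos. Math. 149 (2013).

\bibitem[BLS]{BLS} X.~Blot, D.~Lewa\'nski, S.~Shadrin, \emph{Cohomological representations of quantum tau functions}, arXiv preprint, November 2024.

\bibitem[DRDZ]{DRDZ} X.~Blot, D.~Lewa\'nski, S.~Shadrin, \emph{On the strong DR/DZ equivalence conjecture}, arXiv preprint, 2024.

\bibitem[Bur]{Bur} A.~Buryak, \emph{Double ramification cycles and integrable hierarchies}, Comm. Math. Phys. 336 (2015).

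\bibitem[BDGR]{BDGR} A.~Buryak, B.~Dubrovin, J.~Gu\'er\'e, P.~Rossi, \emph{Integrable systems of double ramification type}, Int. Math. Res. Not. (2020).

\bibitem[BR16]{BR16} A.~Buryak, P.~Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett. Math. Phys. 106 (2016).

\bibitem[BR24]{BR24} A.~Buryak, P.~Rossi, \emph{Bihamiltonian structure of the DR hierarchy in the semisimple case}, arXiv:2408.12397.

\bibitem[BRS]{BRS} A.~Buryak, P.~Rossi, S.~Shadrin, \emph{Towards a bihamiltonian structure for the double ramification hierarchy}, Lett. Math. Phys. 111 (2021), arXiv:2007.00846.

\bibitem[BN]{BN} D.~Butson, S.~Nair, \emph{On the deformation theory of chiral quantizations}, arXiv:2606.27341.

\bibitem[DZ98]{DZ98} B.~Dubrovin, Y.~Zhang, \emph{Bihamiltonian hierarchies in 2D topological field theory at one-loop approximation}, Comm. Math. Phys. 198 (1998).

\bibitem[DZ01]{DZ01} B.~Dubrovin, Y.~Zhang, \emph{Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants}, arXiv:math/0108160.

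\bibitem[FCF]{FCF} \emph{Failure of chiral formality}, arXiv:2612.36115.

\bibitem[FL]{FL} V.~Fateev, S.~Lukyanov, \emph{The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry}, Internat. J. Modern Phys. A 3 (1988).

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996.

\bibitem[Get]{Get} E.~Getzler, \emph{A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. 111 (2002).

\bibitem[GMS]{GMS} V.~Gorbounov, F.~Malikov, V.~Schechtman, \emph{Gerbes of chiral differential operators}, Math. Res. Lett. 7 (2000).

\bibitem[Her]{Her} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge University Press, 2002.

\bibitem[Kac]{Kac} V.~Kac, \emph{Vertex algebras for beginners}, 2nd ed., AMS, 1998.

\bibitem[Li]{Li} H.~Li, \emph{Vertex algebras and vertex Poisson algebras}, Commun. Contemp. Math. 6 (2004).

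\bibitem[LZ]{LZ} S.-Q.~Liu, Y.~Zhang, \emph{Bihamiltonian cohomologies and integrable hierarchies I: a special case}, Comm. Math. Phys. 324 (2013).

\bibitem[Mil]{Mil} T.~Milanov, \emph{Analyticity of the total ancestor potential in singularity theory}, Adv. Math. 255 (2014).

\bibitem[Olv]{Olv} P.~Olver, \emph{Applications of Lie groups to differential equations}, 2nd ed., Springer, 1993.

\bibitem[PS]{PS} N.~Perrin, M.~Smirnov, \emph{On the big quantum cohomology of coadjoint varieties}, arXiv:2112.12436.

\bibitem[Sch]{Sch} G.~Scheja, \emph{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. 144 (1961).

\end{thebibliography}

\end{document}
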